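\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[All but one of the Riesz transforms]{Bounds for all but one of the Riesz transforms imply uniform rectifiability in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, $n$-dimensional Ahlfors-David regular set $E\subset\ree$, $n\ge2$, is uniformly rectifiable as soon as
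$$\sup_{\tau>0}\int_E\left|\int_{\{y\in E:|x-y|>\tau\}}\frac{x_j-y_j}{|x-y|^{n+1}}\,f(y)\,dH^n(y)\right|^2dH^n(x)\le C\int_E|f|^2dH^n$$
for $n$ of the $n+1$ indices $j$. No connectivity is assumed, and $n-1$ indices do not suffice. For any smaller number of components we show that cylinders are the only obstruction to flatness, apart from a Carleson set of balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The David-Semmes problem \cite{DS1,DS2} asks whether an Ahlfors-David regular set on which the Riesz transform is $L^2$ bounded has to be uniformly rectifiable. Mattila, Melnikov and Verdera \cite{MMV} gave a positive answer in the plane. For $n$-dimensional sets in $\ree$, Hofmann, Martell and Mayboroda \cite{HMM} did so for boundaries of domains with interior Corkscrew points and Harnack Chains, and Nazarov, Tolsa and Volberg \cite{NToV} did so in general. A recent preprint of OpenAI \cite{O} treats the remaining codimensions. In all of these theorems the hypothesis concerns the full vector-valued kernel $x/|x|^{n+1}$.

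For one-dimensional measures less is needed. Mateu, Prat and Verdera \cite{MPV} show that, for a measure of linear growth, any one component of the kernel $x/|x|^2$ is controlled by the others. Their proof rests on the positivity behind Menger curvature, which is not available for $n\ge2$. In codimension one they show that a single component is not enough, and they ask whether Lipschitz harmonic capacity is comparable to the capacity defined by all components but one \cite[Section 6]{MPV}. Our main result is the corresponding statement for operators on regular sets. For a unit vector $e$, set
$$\mathcal R^e_\tau f(x):=\int_{\{y\in E:|x-y|>\tau\}}\frac{(x-y)\cdot e}{|x-y|^{n+1}}\,f(y)\,dH^n(y).$$

\begin{theorem}\label{main}
Let $E\subset\ree$, $n\ge2$, be an $n$-dimensional Ahlfors-David regular set. Suppose that
\begin{equation}\label{RT}
\sup_{\tau>0}\int_E|\mathcal R^e_\tau f|^2\,dH^n\le C_E\int_E|f|^2\,dH^n,\qquad f\in L^2(E),
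\end{equation}
for each of $n$ orthonormal vectors $e$. Then $E$ is uniformly rectifiable, with constants depending only on $n$, $C_E$ and the regularity constant. The statement is false with $n-1$ vectors in place of $n$.
\end{theorem}

By \cite{DS1}, the remaining component is then bounded as well. The counterexample for $n-1$ vectors is the product of $\re^{n-1}$ with a planar Cantor set. Our second theorem says that any counterexample has to look like a product. In it, $b\beta(x,r)$ measures how far $E$ is from a hyperplane inside $B(x,r)$, and $\gamma_V(x,r)$ measures how far it is from a union of translates of the subspace $V$ (see Definition \ref{def-coef}).

\begin{theorem}\label{structure}
Let $E\subset\ree$, $n\ge 2$, be an $n$-dimensional Ahlfors-David regular set, and let $V\ne\{0\}$ be a linear subspace. Suppose that \eqref{RT} holds for the vectors of an orthonormal basis of $V$. Then, for each $\eps\in(0,1)$,
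$$\{(x,r):\ b\beta(x,r)>\eps\ \text{ and }\ \gamma_V(x,r)>\eps\}$$
is a Carleson set, with a constant depending only on $n$, $\eps$, $C_E$ and the regularity constant.
\end{theorem}

Both theorems come from a statement about one scalar harmonic function, Proposition \ref{key} below. Its simplest consequence does not mention singular integrals.

\begin{theorem}\label{harmonic}
Let $E\subset\ree$, $n\ge2$, be an $n$-dimensional Ahlfors-David regular set. Suppose that there are $c_0>0$ and a harmonic function $u$ in $\ree\setminus E$, with $|u|\le1$, such that
$$\inf_{c\in\re}\frac1{|B(x,r)|}\int_{B(x,r)}|u-c|\,dY\ge c_0,\qquad x\in E,\quad 0<r<\diam E.$$
Then $E$ is uniformly rectifiable.
\end{theorem}

When $u$ takes only the values $0$ and $1$, this is the known fact that a two-sided Corkscrew condition implies uniform rectifiability \cite{DJ,S}. It may also be compared with the criteria of Garnett, Mourgoglou and Tolsa \cite{GMT}, which involve all bounded harmonic functions.

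The proofs do not use the theorem of \cite{NToV}. They therefore include a proof of that theorem by means of harmonic measure, a possibility raised in \cite{HMM}. Several ideas have antecedents. From \cite{HMM} we take the plan of working in a sawtooth where the Riesz transform is a bounded harmonic function, and of finding exterior Corkscrew points for a region where that function is nearly constant. The use of the maximum principle and of flat limits, and the final appeal to approximation by unions of planes, are present in \cite{NToV}. Extremal limit objects were used for Riesz transforms by Jaye and Nazarov \cite{JN}, and our minimization of a density is related to the induction on mass of David and Jerison \cite{DJ}. The new point is to make two extremal choices in succession, first of the value of the harmonic function and then of the density. Dahlberg's theorem carries the first choice across arbitrarily many scales, and the second forces flatness.

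We do not treat higher codimension, nor measures without lower regularity. For the latter, the full Riesz transform is understood by the work of D\k{a}browski and Tolsa \cite{DT}, but the question of \cite{MPV} on capacities is not settled here.

\subsection{Notation and Definitions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm\itemsep=0.1cm}
\item Constants $c$, $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$ and on the regularity constant, unless more is indicated.
\item $B(X,r)$ is an open ball in $\ree$, and $B^n(p,r)$ is an open ball in $\re^n$. We write $X=(\pi X,X_{n+1})\in\re^n\times\re$. Lebesgue measure in either space is $|\cdot|$.
\item $H^n$ is Hausdorff measure, normalized to agree with Lebesgue measure on $\re^n$.
\item For the closed set $E$ under discussion, $\delta(X):=\dist(X,E)$.
\item A \emph{graph} is a set $\{(p,G(p)):p\in\re^n\}$ with $G:\re^n\to\re$ a $2$-Lipschitz function.
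\end{list}

\begin{definition}({\bf Regularity}).
A nonzero Radon measure $\mu$ on $\ree$, with support $E$, is \emph{regular up to scale $R$}, with constant $C_0$, if $\mu(B(X,r))\le C_0r^n$ for all balls, and $\mu(B(x,r))\ge r^n/C_0$ for $x\in E$ and all finite $r\in(0,R]$. A closed set $E$ is \emph{Ahlfors-David regular} (ADR) if $H^n|_E$ has support $E$ and is regular up to scale $\diam E$.
\end{definition}

\begin{definition}\label{def-coef}({\bf Flat and cylindrical balls}).
For $x\in E$, $r>0$ and $B=B(x,r)$, set
\begin{align*}
b\beta(x,r)&:=\frac1r\inf_P\max\Big\{\sup_{y\in E\cap B}\dist(y,P),\ \sup_{Y\in P\cap B}\delta(Y)\Big\},\\
\gamma_V(x,r)&:=\frac1r\sup\big\{\delta(y+v):\ y\in E\cap B,\ v\in V,\ y+v\in B\big\},
\end{align*}
where $P$ runs over the affine hyperplanes. Then $b\beta\le1$, and
\begin{equation}\label{mono}
r\,b\beta(x,r)\le t\,b\beta(y,t)\qquad\text{if }B(x,r)\subset B(y,t).
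\end{equation}
\end{definition}

\begin{definition}({\bf Carleson sets}).
A set $\mathcal A\subset E\times(0,\diam E)$ is a \emph{Carleson set} if $\int_0^r\int_{E\cap B(x,r)}1_{\mathcal A}(y,t)\,dH^n(y)\,dt/t\le Cr^n$ for some $C$ and all $x\in E$, $0<r<\diam E$.
\end{definition}

\begin{definition}({\bf Uniform Rectifiability}).
An ADR set $E$ is \emph{uniformly rectifiable} (UR) if there is $L$ with the following property: for $x\in E$ and $0<r<\diam E$, some $L$-Lipschitz image of $B^n(0,r)$ meets $E\cap B(x,r)$ in a set of measure at least $r^n/L$.
\end{definition}

We shall verify this property through the following criterion.

\begin{theorem}[{\cite[Proposition II.3.18]{DS2}}]\label{BAUP}
Let $E$ be ADR. Let $\mathcal A_\eps$ be the set of $(x,r)$ for which there is no union of hyperplanes $U$ with $\dist(\cdot,U)\le\eps r$ on $E\cap B(x,r)$ and $\delta\le\eps r$ on $U\cap B(x,r)$. If $\mathcal A_\eps$ is a Carleson set for every $\eps>0$, then $E$ is UR, with quantitative bounds.
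\end{theorem}

The sets in \cite{DS2} are unbounded. A bounded set is reduced to that case by adjoining a hyperplane at distance $\diam E$ from it.

\section{Proofs of Theorems \ref{main}, \ref{structure} and \ref{harmonic}}

\subsection{Preliminaries}

\subsubsection{Dyadic cubes}

\begin{lemma}[\cite{DS1,DS2,Ch}]\label{cubes}
Let $E$ be ADR and $\mu=H^n|_E$. For the integers $k$ with $2^{-k}<\diam E$ there are Borel partitions $\dd_k$ of $E$, each refining the previous one, and there is $\varsigma>0$, such that every $Q\in\dd_k$ satisfies $\diam Q\le\ell(Q):=2^{-k}$, $\mu(Q)\approx\ell(Q)^n$, and
$$\mu\big(\{x\in Q:\dist(x,E\setminus Q)\le s\ell(Q)\}\big)\lesssim s^\varsigma\mu(Q),\qquad0<s\le1.$$
\end{lemma}

We write $\dd=\bigcup_k\dd_k$, and regard cubes of different generations as distinct. Summing over dyadic annuli, the last property gives
\begin{equation}\label{thin}
\int_Q\int_{\{z\notin Q:|x-z|\le s\ell(Q)\}}\frac{d\mu(z)}{|x-z|^n}\,d\mu(x)\lesssim s^\varsigma\mu(Q),\qquad0<s\le1.
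\end{equation}
Set $\widehat Q:=Q\times(\ell(Q)/2,\ell(Q)]$. To prove that $\mathcal A$ is a Carleson set it is enough to show that
\begin{equation}\label{discrete}
\sum_{Q\subset Q_0:\ \widehat Q\cap\mathcal A\ne\emptyset}\mu(Q)\le C\mu(Q_0),\qquad Q_0\in\dd.
\end{equation}
We shall also use the following consequence of regularity, obtained by covering $E$ with balls of radius $sr$:
\begin{equation}\label{volume}
|\{Y\in B(X,r):\delta(Y)<sr\}|\lesssim s\,r^{n+1},\qquad r\lesssim\diam E,\quad0<s\le1.
\end{equation}

\subsubsection{Harmonic measure, perimeter, and graphs}

We need three classical facts.

\smallskip\noindent
{\bf Dahlberg's theorem} \cite{Da}. Let $\mathcal D\subset B(X_0,100)$ be a Lipschitz domain which is starlike with respect to every point of $B(X_0,1)$, and let $\omega$ be its harmonic measure with pole $X_0$. There are $C,c>0$, depending only on $n$, such that
\begin{equation}\label{dahlberg}
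\omega(F)\le CH^n(F)^c,\qquad H^n(F)\le C\omega(F)^c,\qquad F\subset\partial\mathcal D\text{ Borel}.
\end{equation}

\smallskip\noindent
{\bf Sets of finite perimeter} \cite[Theorem 3.59, Proposition 3.62]{AFP}. If $\Omega$ is open and $H^n|_{\partial\Omega}$ is locally finite, then $\nabla1_\Omega=\nu\,H^n|_{\partial^*\Omega}$, where $\partial^*\Omega\subset\partial\Omega$ is the reduced boundary and $\nu$ is the inner unit normal. At each point of $\partial^*\Omega$, the blow-ups of $\Omega$ converge in $L^1_{loc}$ to a half-space, and those of $H^n|_{\partial^*\Omega}$ converge weakly to $H^n$ on the boundary of that half-space.

\smallskip\noindent
{\bf Dorronsoro's theorem} \cite{Do}. Let $G$ be $2$-Lipschitz on $\re^n$, and let $\Theta(p,t):=\inf_A t^{-n-2}\int_{B^n(p,t)}|G-A|^2$, where $A$ runs over affine functions. Then
\begin{equation}\label{dorr}
\int_0^r\int_{B^n(p_0,r)}\Theta(p,t)\,dp\,\frac{dt}t\lesssim r^n.
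\end{equation}

The next lemma is a standard comparison of two regular sets, in the manner of \cite[Part IV]{DS2}. Here and below, $\int_s^r$ is zero if $s\ge r$.

\begin{lemma}\label{graph}
Let $\mu$, with support $E$, be regular up to scale $R$, and let $\Gamma$ be a graph. Then, for $X\in\ree$ and $r\le R$,
$$\int_{B(X,r)}\int_{\dist(y,\Gamma)}^rb\beta(y,t)^{n+2}\,\frac{dt}t\,d\mu(y)\lesssim r^n.$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph of $G$. Put $h:=\delta+\dist(\cdot,\Gamma)$ and $\lambda:=\mu+H^n|_\Gamma$. For $y\in E$ and $\dist(y,\Gamma)<t\le r$, set
$$\eta(y,t):=\frac1t\sup_{(E\cup\Gamma)\cap B(y,6t)}h,\qquad\zeta(y,t):=\frac1t\inf_A\sup_{B^n(\pi y,t)}|G-A|.$$
Vertical distance to $\Gamma$ is at most three times the distance to $\Gamma$, so the part of $\Gamma$ above $B^n(\pi y,t)$ lies in $B(y,6t)$. Using the graph of $A$ as the hyperplane, we get $b\beta\le3\eta+\zeta$.

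On $E\cup\Gamma$ we have $h(Z)\le|Z-y|+t$, so $\eta\le7$. Since $h$ is $2$-Lipschitz, $h\ge\eta t/4$ on a ball of radius $\eta t/8$ centered in $(E\cup\Gamma)\cap B(y,6t)$. Hence $\eta^{n+2}\lesssim t^{-n-2}\int_{B(y,7t)}h^2\,d\lambda$, and $h\le8t$ in this integral. By Fubini's theorem, the total contribution of $\eta$ is at most a constant times
$$\int_{B(X,8r)}\int_{h(Z)/8}^\infty\frac{h(Z)^2}{t^2}\,\frac{dt}t\,d\lambda(Z)\lesssim r^n.$$

The affine function attaining $\Theta(p,2t)$ has gradient $O(1)$. The same reasoning thus gives $\zeta(y,t)^{n+2}\lesssim\Theta(p,2t)$ for all $p\in B^n(\pi y,t)$, and we average this over $p$. For fixed $(p,t)$, the points $y$ with $|\pi y-p|<t$ and $\dist(y,\Gamma)<t$ lie in a ball of radius $6t$. So Fubini's theorem and \eqref{dorr} bound the contribution of $\zeta$ by $Cr^n$.
\end{proof}

\subsubsection{Good points}

Fix $C_0$. A \emph{frame} is a triple $(\mu,R,d)$, where $0<R<\infty$, the measure $\mu$ is regular up to scale $R$ with constant $C_0$, and $d:\ree\to(0,\infty)$ is $1$-Lipschitz. As before, $E$ is the support of $\mu$. In the applications $R$ will be the size of the top cube of a stopping time region, and $d(y)$ the scale at which that region ends near $y$, as in \cite{DS1}. For $y\in E$ put
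$$J(y,r):=\int_{d(y)}^rb\beta(y,t)^{n+2}\,\frac{dt}t.$$
Note that $J(y,Lr)\le J(y,r)+\log L$ for $L\ge1$.

\begin{definition}({\bf Good points}).
Let $M\ge1$. A point $X\notin E$ is \emph{$M$-good} if either $M\delta(X)\ge R$, or the set
\begin{equation}\label{FX}
F_X:=\{y\in E\cap B(X,M\delta(X)):\ J(y,\delta(X))\le M\}
\end{equation}
satisfies $\mu(F_X)\ge\delta(X)^n/M$. This property persists when $M$ increases. We let $N(X)<\infty$ be the infimum of the $M$ for which it holds.
\end{definition}

\begin{lemma}\label{transfer}
Given $M,L\ge1$, there is $M'=M'(n,C_0,M,L)$ such that a point $X$ with $r:=\delta(X)>0$ is $M'$-good in each of the following cases.
\begin{enumerate}
\item[(i)] Some $y\in E\cap B(X,Lr)$ has $d(y)\ge r/L$.
\item[(ii)] Some $M$-good $Z\in B(X,Lr)$ has $\delta(Z)\ge r/L$.
\item[(iii)] For some graph $\Gamma$, the $M$-good points $Z\in\Gamma\cap B(X,2r)$ project under $\pi$ onto a set of outer measure at least $r^n/L$.
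\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $10MLr<R$. The points $Z$ in (ii) and (iii) then have $M\delta(Z)<R$, so that $\mu(F_Z)\ge\delta(Z)^n/M$.

In case (i), $J(\cdot,r)\le\log(2L)$ on $E\cap B(y,r/(2L))$. In case (ii), $J(\cdot,r)\le M+\log L$ on $F_Z\subset B(X,4MLr)$. Either way $X$ is $M'$-good.

In case (iii), Vitali's lemma gives $M$-good points $Z_i\in\Gamma\cap B(X,2r)$ such that the balls $B(Z_i,M\delta(Z_i))\subset B(X,5Mr)$ are disjoint and $\sum_i(M\delta(Z_i))^n\gtrsim r^n/L$. Thus $F:=\bigcup_iF_{Z_i}$ has $\mu(F)\gtrsim r^n/(LM^{n+1})$. If $y\in F_{Z_i}$, then $\dist(y,\Gamma)\le M\delta(Z_i)$, and so
$$J(y,r)\le M+\log M+\int_{\dist(y,\Gamma)}^{5Mr}b\beta(y,t)^{n+2}\,\frac{dt}t.$$
By Lemma \ref{graph} and Chebyshev's inequality, $J(\cdot,r)\le C(M,L)$ on a subset of $F$ with at least half of its measure.
\end{proof}

\subsection{Scheme of the proof}

Fix $\Lambda\ge1$. A \emph{configuration} is a frame together with a harmonic function $w$ in $\ree\setminus E$ such that:
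\begin{enumerate}
\item[(a)] $|w(X)|\le\Lambda$ whenever $d(X)\le10\,\delta(X)$ and $\delta(X)\le R$;
\item[(b)] whenever $x\in E$ and $\Lambda d(x)\le r\le R$, there are $Y,Y'\in B(x,r)$ with $\delta(Y),\delta(Y')\ge r/\Lambda$ and $w(Y)\le\max\{0,\,w(Y')-1\}$.
\end{enumerate}
A similarity $T$ of ratio $s$ carries a configuration to another one, namely $(s^nT_\#\mu,\ sR,\ s\,d\circ T^{-1},\ w\circ T^{-1})$, and it preserves $N$.

\begin{proposition}\label{key}
There is $M=M(n,C_0,\Lambda)$ such that, in every configuration, every $X\notin E$ with $w(X)\ge1$ is $M$-good.
\end{proposition}

Steps 1 and 2 prove this by contradiction. In Step 1 we maximize $w$ among points where $N$ is very large. In the limit $w$ is constant on an open set of locally finite perimeter. This produces flat limits, and we choose one of least density $\rho_*$. In Step 2 we return to configurations close to that limit, and stop at the first scale at which they fail to be flat and horizontal. By Dahlberg's theorem, $w$ is still maximal at most stopping places. Each of these then carries projected mass of density at least $\rho_*$, and strictly more if flatness fails there. This is incompatible with the total mass. In Step 3 we deduce the three theorems.

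\subsection{Step 1: Passing to extremal limits}

Assume that Proposition \ref{key} is false, and set
$$a:=\lim_{M\to\infty}\sup\{w(X):N(X)\ge M\},$$
the supremum being over all configurations and all $X\notin E$. Then $a\ge1$. If $N(X)$ is large, then $\delta(X)\le R$, and $d(X)\le2\delta(X)$ by Lemma \ref{transfer}(i). So $a\le\Lambda$ by (a). By definition, for any sequence of configurations and points,
\begin{equation}\label{limsup}
N_k(X_k)\to\infty\quad\Longrightarrow\quad\limsup_kw_k(X_k)\le a.
\end{equation}

Call a sequence of configurations $(\mu_k,R_k,d_k,w_k)$ \emph{extremal} if there are points $X_k\to X_\infty\in\ree$, with $\delta_k(X_k)$ bounded away from $0$ and $\infty$, such that $N_k(X_k)\to\infty$ and $w_k(X_k)\to a$. Such sequences exist, since we may normalize $X_k=0$ and $\delta_k(0)=1$.

\begin{lemma}\label{limits}
Every extremal sequence has a subsequence with the following properties.
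\begin{enumerate}
\item[(i)] $\mu_k$ converges weakly to a measure $\mu$ which is regular at all scales. If $E$ is its support, $\delta_k\to\dist(\cdot,E)$ locally uniformly.
\item[(ii)] $\sup_{E_k\cap B}d_k\to0$ for every ball $B$, and $N_k(Y)\to\infty$ for every $Y\notin E$.
\item[(iii)] $w_k\to w$ locally uniformly in $\ree\setminus E$. The set $\Omega:=\{Y\notin E:w(Y)=a\}$ is a union of components of $\ree\setminus E$, and it contains $X_\infty$.
\item[(iv)] For $x\in E$ and $r>0$ there is $Y$, with $|Y-x|\le r$, such that $B(Y,r/\Lambda)$ does not meet $E\cup\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N_k(X_k)\to\infty$, we have $R_k\to\infty$, and (i) is the usual compactness of regular measures. If (ii) failed, Lemma \ref{transfer}(i) or (ii) would bound $N_k(X_k)$ along a subsequence. By (ii), on any compact subset of $\ree\setminus E$ we eventually have $d_k\le2\delta_k$, hence $|w_k|\le\Lambda$. So a subsequence converges to a harmonic function $w$. By (ii) and \eqref{limsup}, $w\le a=w(X_\infty)$, and (iii) follows from the strong maximum principle.

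For (iv), take $x_k\in E_k$ tending to $x$. By (ii), condition (b) applies to $(x_k,r)$ for large $k$. In the limit we find $Y$ with $|Y-x|\le r$, $\dist(Y,E)\ge r/\Lambda$ and $w(Y)\le\max\{0,a-1\}<a$. The component containing $Y$ is therefore disjoint from $\Omega$.
\end{proof}

A pair $(\mu,\Omega)$ obtained in this way will be called an \emph{extremal pair}. Similarities carry extremal pairs to extremal pairs. Let $\rho_*$ be the infimum of the numbers $\rho$ for which there is an extremal pair with $\mu=\rho H^n|_P$, where $P$ is a hyperplane.

\begin{lemma}\label{density}
We have $0<\rho_*<\infty$, and the infimum is attained. For every extremal pair $(\mu,\Omega)$, the set $\Omega$ has locally finite perimeter and
\begin{equation}\label{lower}
\mu\ge\rho_*H^n|_{\partial^*\Omega}.
\end{equation}
\end{lemma}

\begin{proof}
We start with a closure property. Suppose that $(\mu^j,\Omega^j)$ are extremal pairs, that $\mu^j\to\rho H^n|_P$ weakly with $\rho>0$, and that a point $X\notin P$ lies in every $\Omega^j$. Then $\rho H^n|_P$ is the measure of an extremal pair. Indeed, by Lemma \ref{limits} we can pick, from the sequence defining $(\mu^j,\Omega^j)$, a configuration with $N(X)\ge j$ and $|w(X)-a|\le1/j$, whose measure is within $1/j$ of $\mu^j$ in a metric for weak convergence. The chosen measures converge to $\rho H^n|_P$. By lower regularity their supports converge locally to $P$, so the chosen configurations form an extremal sequence.

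Now let $(\mu,\Omega)$ be any extremal pair. By regularity, $\mu=\theta H^n|_E$ with $\theta\approx1$. Since $\partial\Omega\subset E$, the set $\Omega$ has locally finite perimeter. Both $\Omega$ and its complement contain balls, so $H^n(\partial^*\Omega)>0$. Let $x\in\partial^*\Omega$ be a Lebesgue point, with respect to $\mu$, of $\theta^{-1}1_{\partial^*\Omega}$. The blow-ups of $\Omega$ at $x$ converge in $L^1_{loc}$ to an open half-space, with boundary $P$ say, and those of $\mu$ converge to $\theta(x)H^n|_P$. Fix $X$ in that half-space. A small ball about $X$ eventually misses the blow-up of $E$ and meets the blow-up of $\Omega$, so it is contained in the latter. The closure property now gives $\theta(x)\ge\rho_*$.

This proves \eqref{lower}, and that $\rho_*<\infty$. Regularity gives $\rho_*\gtrsim1$. Finally, move the members of a minimizing sequence so that $P=\re^n\times\{0\}$ and $(0,1)\in\Omega^j$. The closure property shows that $\rho_*$ is attained.
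\end{proof}

\subsection{Step 2: Harmonic measure and the count of mass}

By Lemma \ref{density}, we may fix an extremal sequence satisfying the conclusions of Lemma \ref{limits}, with
\begin{equation}\label{flat}
\mu_k\to\rho_*H^n|_{\re^n\times\{0\}},\qquad w_k\to a\ \text{ locally uniformly in }\{X_{n+1}>0\}.
\end{equation}
Let $K_k:=E_k\cap\overline{B(0,100)}$. There are $h_k\to0$ such that $|y_{n+1}|\le h_k$ and $d_k(y)\le h_k$ for $y\in K_k$, and $\dist(q,\pi K_k)\le h_k$ for $|q|\le4$. Throughout this step $k$ is large.

Set $\alpha:=1/(4\Lambda)$. A pair $(q,r)$, with $q\in\re^n$, $|q|\le4$ and $0<r\le1$, is a \emph{defect} if at least one of the following holds:
\begin{enumerate}
\item[(D1)] $\dist(q,\pi K_k)\ge r$;
\item[(D2)] there are $y,z\in K_k$ with $|\pi y-q|,|\pi z-q|\le r$ and $|y_{n+1}-z_{n+1}|\ge\alpha r$;
\item[(D3)] there is $y\in K_k$ with $|\pi y-q|\le r$ and $d_k(y)\ge r$.
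\end{enumerate}
These are closed conditions. Every defect has $r\le2h_k/\alpha$, and every pair with $r\le\min_{K_k}d_k$ is a defect. For $p\in\re^n$ define
$$D_k(p):=\sup_{(q,r)\text{ a defect}}\Big(r-\frac{|p-q|}{100}\Big)^+.$$
This function is $\frac1{100}$-Lipschitz and tends to zero uniformly as $k\to\infty$. For $|p|\le4$ it is positive, and the supremum is attained.

For $|p|\le4$, let $y^k(p)\in K_k$ minimize $|\pi y-p|$. No pair $(p,r)$ with $D_k(p)<r\le1$ is a defect. Consequently,
\begin{gather}
|\pi y^k(p)-p|\le D_k(p),\qquad d_k(y^k(p))\le D_k(p),\label{near}\\
|y_{n+1}-y^k(p)_{n+1}|\le\alpha\max\{D_k(p),|\pi y-p|\},\qquad y\in K_k.\label{cone}
\end{gather}
(When the maximum is at least $1$, \eqref{cone} holds because $2h_k\le\alpha$.) Now put
$$g_k(p):=\max_{y\in K_k}\big(y_{n+1}-|\pi y-p|\big),\qquad G_k:=g_k+2D_k,\qquad Z_k(p):=(p,G_k(p)).$$
The function $g_k$ is $1$-Lipschitz, $K_k$ lies on or below its graph, and $G_k$ is $2$-Lipschitz. By \eqref{near} and \eqref{cone},
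\begin{equation}\label{gk}
|g_k(p)-y^k(p)_{n+1}|\le D_k(p),\qquad|p|\le4.
\end{equation}
In particular $G_k\to0$ uniformly for $|p|\le4$. Consider the domain
$$\mathcal D_k:=\{(p,t):\ |p|<4,\ G_k(p)<t<20\}.$$
A point of its closure has the form $X=(p,g_k(p)+s)$ with $2D_k(p)\le s\le21$. Its distance to $K_k$ is at least $s/\sqrt2$, and its distance to $E_k\setminus K_k$ exceeds $s$. Also $|X-y^k(p)|\le s+2D_k(p)\le2s$. Therefore
\begin{equation}\label{inside}
s/2\le\delta_k(X)\le2s,\qquad d_k(X)\le D_k(p)+2s\le5\delta_k(X).
\end{equation}
So $w_k$ is harmonic near $\overline{\mathcal D_k}$, and $|w_k|\le\Lambda$ on $\overline{\mathcal D_k}$ by (a).

\begin{lemma}\label{persist}
There are Borel sets $A_k\subset B^n(0,3)$, with $|B^n(0,3)\setminus A_k|\to0$, such that $N_k(Z_k(p))\to\infty$ and $w_k(Z_k(p))\to a$, uniformly for $p\in A_k$.
\end{lemma}

\begin{proof}
Let $X_0:=(0,15)$. Then $\delta_k(X_0)\to15$, $N_k(X_0)\to\infty$ and $w_k(X_0)\to a$. Apply Lemma \ref{transfer}(iii) to $X_0$ and the graph of $G_k$. For each fixed $M$ it gives, in outer measure,
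\begin{equation}\label{fewgood}
|\{p\in B^n(0,4):N_k(Z_k(p))<M\}|\to0.
\end{equation}

Fix $\eta>0$. By the definition of $a$, there is $M$ such that $N(X)\ge M$ implies $w(X)\le a+\eta$. So, by \eqref{fewgood}, the part of the bottom of $\partial\mathcal D_k$ where $w_k>a+\eta$ has $H^n$ measure tending to zero. By \eqref{flat}, the same is true of the top and of the lateral boundary.

The domain $\mathcal D_k$ is starlike with respect to every point of $B(X_0,1)$, so \eqref{dahlberg} holds for its harmonic measure $\omega_k$ with pole $X_0$. Since $|w_k|\le\Lambda$ and $\eta$ is arbitrary, we get $\int(w_k-a)^+d\omega_k\to0$. Hence
$$\int|w_k-a|\,d\omega_k=2\int(w_k-a)^+\,d\omega_k-\big(w_k(X_0)-a\big)\to0.$$
By the second inequality in \eqref{dahlberg}, $w_k\circ Z_k\to a$ in measure on $B^n(0,4)$. The lemma follows from this and \eqref{fewgood}, on letting $M\to\infty$ slowly with $k$.
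\end{proof}

Next we measure the projected mass at the stopping scale. Fix a continuous radial function $\chi\ge0$ on $\re^n$, with integral $1$, which is positive exactly on $B^n(0,10)$. For $|p|\le3$ set
$$\varphi_{k,p}(v):=\frac1{D_k(v)^n}\,\chi\Big(\frac{v-p}{D_k(v)}\Big),$$
with the value $0$ where $D_k(v)=0$, and
$$\mathcal E_k(p):=\int_{K_k}\varphi_{k,p}(\pi y)\,d\mu_k(y)-\rho_*\int_{\re^n}\varphi_{k,p}(v)\,dv.$$
If $\varphi_{k,p}(v)\ne0$, then $|D_k(p)-D_k(v)|\le D_k(v)/10$, and so $|v-p|<12D_k(p)$. In particular $\mathcal E_k\ge-C$.

Given points $p_k\in A_k$, we shall rescale by
$$T_k(X):=\frac{X-\big(p_k,\ y^k(p_k)_{n+1}\big)}{D_k(p_k)}.$$

\begin{lemma}\label{wall}
Let $p_k\in A_k$, for $k$ in an infinite set. Along a subsequence, the configurations rescaled by $T_k$ form an extremal sequence, converging as in Lemma \ref{limits} to a pair $(\wt\mu,\wt\Omega)$, and $\mathcal E_k(p_k)$ has a nonnegative limit. If this limit is zero, then the support $\wt E$ of $\wt\mu$ satisfies
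\begin{equation}\label{disc}
\wt E\cap\big(B^n(0,9)\times\re\big)=B^n(0,9)\times\{t_0\}\qquad\text{for some }t_0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{gk}, $T_kZ_k(p_k)=(0,s_k)$ with $1\le s_k\le3$. By \eqref{inside}, the distance from this point to $T_kE_k$ lies in $[1,4]$. So Lemma \ref{persist} shows that a subsequence is extremal, and we apply Lemma \ref{limits} to it. The sets $T_k(E_k\setminus K_k)$ leave every compact set. Thus \eqref{cone} implies that $\wt E$ is disjoint from the two connected open sets
$$U^\pm:=\{(v,t):\ \pm t>\alpha\max\{1,|v|\}\}.$$
The limit of the points $(0,s_k)$ lies in $U^+\cap\wt\Omega$, so $U^+\subset\wt\Omega$.

By \eqref{near}, $\wt E$ contains a point $(v_0,0)$ with $|v_0|\le1$. Lemma \ref{limits}(iv) with $r=1$ gives a ball $B(Y,1/\Lambda)$, with $|\pi Y|\le2$, which is disjoint from $\wt\Omega$. Its vertical diameter has length $2/\Lambda>4\alpha$, so the ball meets $U^+\cup U^-$. It must then meet $U^-$. We conclude that $U^-\cap\wt\Omega=\emptyset$.

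Let $\varphi\in C^1_c(\re^n)$. Test the identity $\partial_{n+1}1_{\wt\Omega}=\nu_{n+1}H^n|_{\partial^*\wt\Omega}$ against $\varphi(v)\zeta(t)$, where $\zeta\in C_c^1(\re)$ equals $1$ on a long interval about $0$. By what we know about $U^\pm$, this gives
$$\int_{\re^n}\varphi\,dv=\int_{\partial^*\wt\Omega}(\varphi\circ\pi)\,\nu_{n+1}\,dH^n.$$
The identity extends to $\varphi\in C_c(\re^n)$ by approximation. Therefore
\begin{multline}\label{gain}
\int\varphi\circ\pi\,d\wt\mu-\rho_*\int\varphi\,dv\\
=\int\varphi\circ\pi\,d\big(\wt\mu-\rho_*H^n|_{\partial^*\wt\Omega}\big)+\rho_*\int_{\partial^*\wt\Omega}(\varphi\circ\pi)(1-\nu_{n+1})\,dH^n.
\end{multline}
For $\varphi\ge0$ both terms on the right are nonnegative, the first by \eqref{lower}.

The functions $v\mapsto D_k(p_k+D_k(p_k)v)/D_k(p_k)$ are $\frac1{100}$-Lipschitz and equal $1$ at the origin. Along a subsequence they converge uniformly on $\{|v|\le12\}$ to a function $\wt D$. Then $D_k(p_k)^n\varphi_{k,p_k}(p_k+D_k(p_k)v)$ converges uniformly to
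$$\varphi(v):=\wt D(v)^{-n}\chi\big(v/\wt D(v)\big),$$
extended by zero for $|v|>12$. This function is continuous, and positive on $B^n(0,9)$. By \eqref{cone}, the parts of $T_kK_k$ above $B^n(0,12)$ stay in a fixed compact set. So $\mathcal E_k(p_k)$ converges to the quantity \eqref{gain}, which is nonnegative.

If it is zero, then in the cylinder $B^n(0,9)\times\re$ we have $\wt\mu=\rho_*H^n|_{\partial^*\wt\Omega}$, and $\nu=(0,1)$ almost everywhere on $\partial^*\wt\Omega$. The second fact says that, in the cylinder, $1_{\wt\Omega}$ is almost everywhere a nondecreasing function of $t$ alone. So it is the indicator of $\{t>t_0\}$ for some finite $t_0$, and the first fact gives \eqref{disc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $\psi\in C_c(B^n(0,3))$ with $0\le\psi\le1$ and $\psi=1$ on $B^n(0,2)$. Since $\int\chi=1$ and $D_k\to0$ uniformly, the functions $\psi_k(v):=\int\psi(p)\varphi_{k,p}(v)\,dp$ are supported in $B^n(0,4)$ and converge uniformly to $\psi$. By Fubini's theorem and \eqref{flat},
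$$\int\psi\,\mathcal E_k\,dp=\int_{K_k}\psi_k\circ\pi\,d\mu_k-\rho_*\int\psi_k\,dv\to0.$$
Lemma \ref{wall} shows that $\liminf_k\inf_{A_k}\mathcal E_k\ge0$. Since $\mathcal E_k\ge-C$ and $|B^n(0,3)\setminus A_k|\to0$, the negative part of $\mathcal E_k$ tends to zero in $L^1(B^n(0,3))$. It follows that
\begin{equation}\label{L1}
\int_{B^n(0,2)}|\mathcal E_k|\,dp\to0.
\end{equation}

For each $p\in B^n(0,1)$ choose a defect $(q,r)$ attaining $D_k(p)$. Then $|p-q|<100r$. Also $r\le D_k(q)\le D_k(p)+|p-q|/100=r$, so $D_k(q)=r$. Let $P_k\subset B^n(0,2)$ be the union of the balls $B^n(q,r)$ so obtained. Their $100$-fold dilates cover $B^n(0,1)$, so $|P_k|\gtrsim1$ by Vitali's lemma. By \eqref{L1} we can choose $p_k\in P_k\cap A_k$ with $\mathcal E_k(p_k)\to0$. These points come with defects $(q_k,r_k)$ such that
$$|p_k-q_k|<r_k,\qquad|D_k(p_k)-r_k|\le r_k/100.$$

Apply Lemma \ref{wall}, so that \eqref{disc} holds. Passing to a subsequence, we may assume that all the defects are of the same type, and that $(q_k-p_k)/D_k(p_k)\to q$ and $r_k/D_k(p_k)\to r$. Here $1/2\le r\le2$ and $|q|\le2$. We use the convergence of supports in Lemma \ref{limits}(i), and the fact that points of $T_kK_k$ with bounded projection are bounded, by \eqref{cone}.

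\smallskip\noindent{\bf Case 1}: (D1) holds. Then $\wt E$ has no point above $q$, contrary to \eqref{disc}.

\smallskip\noindent{\bf Case 2}: (D2) holds. Then $\wt E$ has two points above $\overline{B^n(q,r)}$ whose heights differ by at least $\alpha r$, again contrary to \eqref{disc}.

\smallskip\noindent{\bf Case 3}: (D3) holds. Then the rescaled functions $d_k$ are at least $1/2$ along a bounded sequence of points of $T_kE_k$, contrary to Lemma \ref{limits}(ii).

\smallskip Each case is impossible, so the assumption made at the start of Step 1 is false.
\end{proof}

\subsection{Step 3: From good points to UR}

From now on $E$ is a fixed ADR set and $\mu=H^n|_E$.

\begin{lemma}\label{packing}
Let $T\in\dd$, let $(\mu,\ell(T),d)$ be a frame, and let $\eps,\kappa\in(0,1)$. Let $\mathcal B$ be a finite family of subcubes of $T$. Suppose that for each $Q\in\mathcal B$:
\begin{enumerate}
\item[(i)] $d\le\ell(Q)$ on $Q$;
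\item[(ii)] $b\beta(x_Q,r_Q)>\eps$ for some $(x_Q,r_Q)\in\widehat Q$;
\item[(iii)] there is an $M$-good point $X_Q\in B(x_Q,2\ell(Q))$ with $\delta(X_Q)\ge\kappa\ell(Q)$.
\end{enumerate}
Then $\sum_{Q\in\mathcal B}\mu(Q)\le C(\eps,\kappa,M)\,\mu(T)$.
\end{lemma}

\begin{proof}
Constants here may depend on $\eps,\kappa,M$. The cubes with $2M\ell(Q)\ge\ell(T)$ belong to boundedly many generations, so we discard them. For the others $M\delta(X_Q)<\ell(T)$, so the set $F_Q:=F_{X_Q}$ of \eqref{FX} has $\mu(F_Q)\gtrsim\mu(Q)$.

Let $L:=2M+3$ and $y\in F_Q$. Then $|y-x_Q|\le(L-1)\ell(Q)$, so $d(y)\le L\ell(Q)$. By \eqref{mono}, $b\beta(y,t)\ge\eps/(4L)$ for $L\ell(Q)\le t\le2L\ell(Q)$. Suppose that $y$ lies in sets $F_Q$ from $m$ different generations, and let $Q$ be a largest of these cubes. Then
$$m\Big(\frac\eps{4L}\Big)^{n+2}\log2\le J(y,2L\ell(Q))\le M+\log\frac{2L}\kappa.$$
Within one generation, $y$ lies in boundedly many of the sets $F_Q$. So these sets have bounded overlap. They all lie within distance $L\ell(T)$ of $T$, and the lemma follows.
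\end{proof}

\begin{proof}[Proof of Theorem \ref{harmonic}]
By \eqref{volume} and the hypothesis, there is $\kappa=\kappa(c_0)$ such that each ball $B(x,r)$, with $x\in E$ and $r<\diam E$, contains points $Y,Y'$ with $\delta(Y),\delta(Y')\ge\kappa r$ and $u(Y')-u(Y)\ge c_0/2$. Let $w:=1+2(u+1)/c_0\ge1$. For $Q_0\in\dd$ and any constant function $d\equiv\tau>0$, the quadruple $(\mu,\ell(Q_0),d,w)$ is a configuration, with $\Lambda=\Lambda(c_0)$. By Proposition \ref{key}, every point off $E$ is $M$-good. So Lemma \ref{packing} applies to the cubes $Q\subset Q_0$ with $\ell(Q)\ge\tau$ for which $\widehat Q$ meets $\{b\beta>\eps\}$. Letting $\tau\to0$, we obtain \eqref{discrete} for this set. Theorem \ref{BAUP} finishes the proof.
\end{proof}

We turn to the Riesz transforms. Fix $Q_0\in\dd$, and a ball $B_0$ of radius $10\ell(Q_0)$ centered in $Q_0$. Let $e$ be a unit vector satisfying \eqref{RT}, and set
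$$\mathcal K(X):=\frac{X\cdot e}{|X|^{n+1}},\qquad u^e(Y):=\int_{B_0}\mathcal K(Y-z)\,d\mu(z).$$
The function $u^e$ is locally integrable and harmonic off $E$. In the sense of distributions,
\begin{equation}\label{laplace}
\Delta u^e=c_n\,\partial_e(\mu|_{B_0}),\qquad c_n>0.
\end{equation}
Let $f^e$ be a weak limit in $L^2(\mu)$ of $\mathcal R^e_\tau1_{B_0}$ along a sequence $\tau\to0$. Then $\|f^e\|_2^2\lesssim C_E\,\mu(Q_0)$. Since $\mathcal K$ is odd, \eqref{thin} shows that the $\mu$-average of $f^e$ over a cube $Q\subset Q_0$ is
\begin{equation}\label{mean}
f^e_Q=\frac1{\mu(Q)}\int_Q\int_{B_0\setminus Q}\mathcal K(x-z)\,d\mu(z)\,d\mu(x).
\end{equation}
We omit the superscript $e$ when it is fixed.

\begin{lemma}\label{values}
Let $Q\subset Q_0$, $\ell=\ell(Q)$ and $Q^*:=\{Y\notin E:\dist(Y,Q)\le10\ell\}$.
\begin{enumerate}
\item[(i)] $|u(Y)-f_Q|\lesssim1+\log^+(\ell/\delta(Y))$ for $Y\in Q^*$.
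\item[(ii)] $\int_{Q^*\cap\{\delta<\kappa\ell\}}|u-f_Q|\,dY\lesssim\kappa^{1/2}\ell^{n+1}$ for $0<\kappa<1$.
\item[(iii)] Given $\vartheta>0$, there are $\kappa=\kappa(\vartheta)>0$ and points $Y^\pm$ with $\dist(Y^\pm,Q)\le\ell$, $\delta(Y^\pm)\ge\kappa\ell$ and $\pm(u(Y^\pm)-f_Q)\le\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $30\ell$ centered in $Q$. The points $z\in B$ contribute $O(1+\log^+(\ell/\delta(Y)))$ to $u(Y)$, and $O(1)$ to \eqref{mean}, by \eqref{thin}. For $z\notin B$ and $x\in Q$ we have $|\mathcal K(Y-z)-\mathcal K(x-z)|\lesssim\ell|x-z|^{-n-1}$, which has integral $O(1)$. This proves (i), and (ii) follows from (i) and \eqref{volume}.

For (iii), let $0<s<1$, and let $\psi$ be the indicator of $B(0,s\ell)$ divided by its volume. By Newton's theorem, $\mathcal K*\psi(X)=X\cdot e/\max\{|X|,s\ell\}^{n+1}$. This kernel is odd and bounded, is dominated by $|X|^{-n}$, and equals $\mathcal K$ for $|X|\ge s\ell$. So \eqref{mean} and \eqref{thin} give
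$$\frac1{\mu(Q)}\int_Qu*\psi\,d\mu=f_Q+O(s^\varsigma).$$
The left side equals $\int u\,\Psi\,dY$, where $\Psi:=\psi*(\mu|_Q)/\mu(Q)$ is a probability density, supported within distance $\ell$ of $Q$, with $\Psi\lesssim(s\ell)^{-n-1}$. By (ii) and \eqref{volume},
$$\Big|\int_{\{\delta\ge\kappa\ell\}}(u-f_Q)\Psi\,dY\Big|\lesssim s^\varsigma+\frac{\kappa^{1/2}}{s^{n+1}},\qquad\int_{\{\delta<\kappa\ell\}}\Psi\,dY\lesssim\frac\kappa{s^{n+1}}.$$
Choose $s$, and then $\kappa$, so that the first quantity is less than $\vartheta/2$ and the second is less than $1/2$. Then neither $u-f_Q$ nor $f_Q-u$ can exceed $\vartheta$ on all of $\{\delta\ge\kappa\ell,\ \Psi>0\}$.
\end{proof}

\begin{lemma}\label{cylinder}
Under the hypotheses of Theorem \ref{structure}, there are $\vartheta,\kappa\in(0,1)$, depending on $\eps$, with the following property. If $Q\subset Q_0$, $(x,r)\in\widehat Q$ and $\gamma_V(x,r)>\eps$, then for some vector $e$ of the basis of $V$ there is $X_Q\in B(x,2r)$ with
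\begin{equation}\label{jump}
\delta(X_Q)\ge\kappa\ell(Q),\qquad|u^e(X_Q)-f^e_Q|\ge4\vartheta.
\end{equation}
\end{lemma}

\begin{proof}
There are $y\in E\cap B(x,r)$ and $v\in V$ with $y+v\in B(x,r)$ and $\delta(y+v)>\eps r$. Take $0\le\varphi\in C_c^\infty(B(y,\eps r))$, equal to $1$ on $B(y,\eps r/2)$, with $|\nabla^2\varphi|\lesssim(\eps r)^{-2}$. Set $\Phi(Y):=\int_0^1\varphi(Y-sv)\,ds$. This function is supported in $B(x,2r)\subset B_0$, and $v\cdot\nabla\Phi=\varphi-\varphi(\cdot-v)$. The last term vanishes on $E$, so $\int v\cdot\nabla\Phi\,d\mu\gtrsim(\eps r)^n$. Since $|v|\le2r$, for some basis vector $e$ we have, by \eqref{laplace},
$$\eps^nr^{n-1}\lesssim\Big|\int\partial_e\Phi\,d\mu\Big|\approx\Big|\int(u^e-f^e_Q)\,\Delta\Phi\,dY\Big|\lesssim\frac1{(\eps r)^2}\int_{B(x,2r)}|u^e-f^e_Q|\,dY.$$
For small $\kappa$, Lemma \ref{values}(ii) allows us to remove $\{\delta<\kappa\ell(Q)\}$ from the last integral. This gives \eqref{jump} with $\vartheta=c\,\eps^{n+2}$.
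\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We verify \eqref{discrete}. By Lemma \ref{cylinder}, it is enough to fix one basis vector $e$ and to bound $\sum_{Q\in\mathcal B}\mu(Q)$, where $\mathcal B$ is a finite family of cubes $Q\subset Q_0$ of the following kind: there is $(x_Q,r_Q)\in\widehat Q$ with $b\beta(x_Q,r_Q)>\eps$, and there is $X_Q\in B(x_Q,2r_Q)$ satisfying \eqref{jump}. Let $\tau$ be the least length of a cube of $\mathcal B$. We ignore all cubes of length less than $\tau$.

We divide the subcubes of $Q_0$ into trees, with $Q_0$ as the first top. Given a top $T$, the next tops are the maximal cubes $T'\subset T$ with $|f_{T'}-f_T|>\vartheta$. The tree $\mathcal S(T)$ consists of the subcubes of $T$ which are neither one of the $T'$ nor a descendant of one. For each tree, sum the martingale differences of $f$ over its cubes. These sums are orthogonal, and the one belonging to $T$ equals $f_{T'}-f_T$ on each $T'$. Hence
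\begin{equation}\label{tops}
\sum_{T\text{ a top}}\mu(T)\le\mu(Q_0)+\vartheta^{-2}\|f\|_2^2\lesssim(1+C_E\vartheta^{-2})\,\mu(Q_0).
\end{equation}

Fix a top $T$, and set
$$R:=\ell(T),\qquad d(X):=\min_{Q\in\mathcal S(T)}\big(\ell(Q)+\dist(X,Q)\big),\qquad w^\pm:=\pm\frac{u-f_T}\vartheta-2.$$
If $d(X)\le t\le10R$, there is a cube $Q\in\mathcal S(T)$ with
\begin{equation}\label{ancestor}
\dist(X,Q)\le t,\qquad t/10\le\ell(Q)\le t.
\end{equation}
Indeed, start from a cube attaining $d(X)$, and take its largest ancestor in $\mathcal S(T)$ of length at most $t$.

We claim that $(\mu,R,d,w^\pm)$ are configurations, with $\Lambda=\Lambda(\eps)\ge4$. Recall that $|f_Q-f_T|\le\vartheta$ for $Q\in\mathcal S(T)$. For (a), use \eqref{ancestor} with $t=10\delta(X)$. Then $X\in Q^*$ and $\ell(Q)\le10\delta(X)$, so Lemma \ref{values}(i) gives $|w^\pm(X)|\lesssim1/\vartheta$. For (b), use \eqref{ancestor} with $X=x$ and $t=r/4$. The points $Y^\pm$ of Lemma \ref{values}(iii) lie in $B(x,r)$, and they satisfy $\delta(Y^\pm)\ge\kappa(\vartheta)r/40$ and $w^\pm(Y^\pm)\le0$. So (b) holds with $Y=Y'=Y^\pm$.

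If $Q\in\mathcal B\cap\mathcal S(T)$, then $|u(X_Q)-f_T|\ge3\vartheta$ by \eqref{jump}, so one of the numbers $w^\pm(X_Q)$ is at least $1$. By Proposition \ref{key}, $X_Q$ is $M$-good for the frame $(\mu,R,d)$, with $M=M(\eps)$. Also $d\le\ell(Q)$ on $Q$. Lemma \ref{packing} now yields
$$\sum_{Q\in\mathcal B\cap\mathcal S(T)}\mu(Q)\le C(\eps)\,\mu(T).$$
Summing over the tops with \eqref{tops} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be the hyperplane spanned by the $n$ given vectors. If $\gamma_V(x,r)\le\eps/2$, then the union of hyperplanes $U=(E\cap B(x,r))+V$ shows that $(x,r)\notin\mathcal A_\eps$. If $b\beta(x,r)\le\eps/2$, a single hyperplane does the same. So $\mathcal A_\eps$ is a Carleson set by Theorem \ref{structure}, and $E$ is UR by Theorem \ref{BAUP}.

It remains to show that $n-1$ vectors do not suffice (for one vector, compare \cite[Section 6]{MPV}). Let $F_0\subset[0,1]^2$ be the four corners Cantor set of ratio $1/4$, let $F:=\bigcup_{i\ge0}4^iF_0$, and let $E:=\re^{n-1}\times F$. The product of Lebesgue measure and $H^1|_F$ is regular at all scales. It is therefore comparable to $H^n|_E$, and we may use it in \eqref{RT}. Every disc centered on $F$ contains the four vertices of a square of comparable size which belong to $F$. So $b\beta\gtrsim1$ at all points and scales, and $E$ is not UR by \cite[Theorem I.2.4]{DS2}.

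Fix $j\le n-1$. The sharp truncation of $X_j/|X|^{n+1}$ at $\tau$ differs from $X_j(|X|^2+\tau^2)^{-(n+1)/2}$ by $O(\tau^2(\tau+|X|)^{-n-2})$. By Schur's test, this error defines a uniformly bounded operator. Between the fibers over $z,z'\in F$, the smoothed kernel acts by convolution in $\re^{n-1}$ with $s^{-n}k(\cdot/s)$, where
$$k(v):=v_j(1+|v|^2)^{-(n+1)/2},\qquad s:=(|z-z'|^2+\tau^2)^{1/2}.$$
The function $k$ is odd, and $(1+|v|^{1/2})k$ and $\nabla k$ are integrable on $\re^{n-1}$. So $|\widehat k(\xi)|\lesssim\min\{|\xi|^{1/2},|\xi|^{-1}\}$. After a Fourier transform in $\re^{n-1}$ we are left, for each $\xi\ne0$, with an operator on $L^2(F)$ whose kernel is $s^{-1}\widehat k(s\xi)$. Since $H^1(\{z'\in F:s\le t\})\lesssim t$,
$$\int_Fs^{-1}|\widehat k(s\xi)|\,dH^1(z')\lesssim\sum_{i\in\mathbb Z}\min\big\{(2^i|\xi|)^{1/2},(2^i|\xi|)^{-1}\big\}\lesssim1,$$
uniformly in $z$, $\xi$ and $\tau$. Schur's test and Plancherel's theorem give \eqref{RT} for the first $n-1$ coordinate vectors.
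\end{proof}

\end{document}
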